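# Response theory for gapless systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify Kubo's formula at zero temperature for localized perturbations of arbitrary interacting quantum lattice systems. No spectral, local or mobility gap is assumed, and the interaction need not be weak. We only exclude a null set of values of finitely many local coupling constants.

More precisely, let a perturbation of strength $\varepsilon$ be switched on at rate $\eta$. Then response theory holds to all orders in the parameter $\varepsilon/\sqrt\eta$, with bounds that are uniform in the Hamiltonian and the volume. The threshold $\eta\approx\varepsilon^2$ is sharp up to logarithms. For slower switching, the only obstruction is an orthogonality catastrophe much stronger than Anderson's.

We rule out this obstruction for Fermi gases with an arbitrarily strongly interacting defect, which include metals, quantum dots and gapless Hall edges. For these systems Kubo's formula holds in every order of limits and uniformly for all times.

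## 1 Introduction

Linear response theory is routinely applied to metals, ordered magnets, glasses and quantum dots, all of which are typically gapless. Its mathematical justification for interacting ground states, however, rests almost entirely on a spectral gap. The gap makes the Liouvillian invertible and so permits adiabatic perturbation theory. Henheik and Wessel [HW] showed that a gap is needed only near the perturbation. This leaves the following question:

> What remains of response theory if the perturbation acts where there is no gap at all?

We answer this question for localized perturbations of ground states. The paper has two goals.

1. We find a substitute for the gap that *every* Hamiltonian possesses at almost all values of its local couplings, and determine the switching rates for which it yields response theory (Sections 3.1 and 4.2).
2. We identify what can go wrong for slower switching, and show that it does not happen in Fermi gases with interacting defects (Sections 3.2 and 4.1).

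### 1.1 Response theory in many-body quantum systems

Let $\omega$ be a ground state, and switch on a perturbation $\varepsilon V$ during a time $1/\eta$. Kubo's formula [K] predicts that the expectation of an observable $B$ changes by $\varepsilon\sigma_{B,1}+o(\varepsilon)$, where

$$\sigma_{B,1}=\lim_{\gamma\downarrow0}\,-i\int_0^\infty e^{-\gamma s}\,\omega\big([B(s),V]\big)\,ds .\tag{1.1}$$

Here $B(s)$ is the unperturbed Heisenberg evolution. At fixed $\eta$, the expansion in $\varepsilon$ can be justified in great generality [BP], but the small parameter of the Dyson series is $\varepsilon/\eta$. The difficulty lies in the long-time regime. It was stressed by van Kampen [vK] and is part of Simon's problem of justifying Kubo's formula [S]; see also [DJP].

For gapped interacting systems the problem was solved in [BDF, T]. These results were extended to a gap in the bulk [HT], to a local gap [HW], and to low temperatures [GLMP, HLW]. Results without a gap cover special classes:

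- non-interacting systems with a mobility gap [DEF];
- one-dimensional systems and edge modes in a scaling limit [PS], where the general gapless case is named as an open problem;
- fermionic reservoirs at positive temperature with a weak local interaction [JOP].

The gapless adiabatic theorem [AE] requires a smooth family of ground state projections. In a metal no such family exists, because of Anderson's orthogonality catastrophe [A]: an arbitrarily weak local potential makes the new ground state orthogonal to the old one.

### 1.2 A local stability condition

Let $K\ge0$ be the Hamiltonian with the ground state energy subtracted, and put $\tilde V=V-\omega(V)$. Our substitute for the gap is the inequality

$$|\langle\psi,\tilde V\psi\rangle|^2\le4\chi\,\langle\psi,K\psi\rangle\qquad\text{for all unit vectors }\psi .\tag{1.2}$$

It allows excitations of arbitrarily small energy, provided that they change the expectation of $V$ only slightly. A unique ground state with gap $g$ satisfies (1.2) with $\chi$ of order $\|V\|^2/g$.

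Unlike a gap condition, (1.2) need not be verified model by model. The ground state energy is a concave Lipschitz function of the coupling constant of $V$. Its second derivative is therefore a finite measure, and (1.2) holds wherever the maximal function of this measure is at most $\chi$. Using concavity to bound susceptibilities on average is familiar from disordered systems [AW]. Here it is used to control the dynamics.

### 1.3 Discussion of our main result

Write $\Sigma_B^{\varepsilon,\eta,f}(t)$ for the change in the expectation of $B$, where $f$ is the switching function and $t\ge0$ is the slow time.

**Main Result** (see Theorems 3.2, 3.4, 4.1 and 4.2). *Let $V$ and $B$ be localized, and start from a ground state of $H_0+\lambda_1V+\lambda_2B$ in the sense of Section 2.2. Consider the statement*

$$\Sigma_B^{\varepsilon,\eta,f}(t)=\varepsilon\sigma_{B,1}+o(\varepsilon)\qquad\text{as }\varepsilon,\eta\to0 .\tag{1.3}$$

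*(a) For every $H_0$ and almost every $\lambda$, (1.3) holds whenever $\eta\gg\varepsilon^2$. In this regime the response has an expansion to all orders.*

*(b) For some spin chain, (1.3) fails on a whole interval of couplings whenever $\eta\le\varepsilon^2|\log\varepsilon|^{-4}$.*

*(c) If (1.3) fails on a set of positive measure, then there are ground states whose couplings differ by $\varepsilon$ and which can be told apart by observing $V$ or $B$ for a time of order $\varepsilon^{-2}$.*

*(d) For a Fermi gas with a defect of arbitrary interaction strength, (1.3) holds for almost every $\lambda$, with no relation between $\varepsilon$ and $\eta$, and uniformly in $t\ge0$.*

To our knowledge, (a) is the first justification of Kubo's formula beyond the Dyson regime that makes no hypothesis on the Hamiltonian. Part (d) includes the order of limits in which $t\to\infty$ and $\eta\to0$ come first. For comparison, [HW] requires a gap near the perturbation and $\eta\ge\varepsilon^m$, and its error grows with $t$.

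The catastrophe in (c) is far stronger than Anderson's, where the overlap in a system of size $L$ decays only like $L^{-c\varepsilon^2}$. Our proof of (d) does not use this exponent. We show instead that the cloud of soft excitations that distinguishes the ground states moves away from the defect and cannot be seen in the future. This idea is borrowed from the treatment of infrared sectors in quantum electrodynamics [BuR, CD].

Our results concern zero temperature and localized perturbations. For an extensive perturbation the constant $\chi$ grows with the volume, so we do not recover the results of [BDF, T, HW] in that case. Also, our higher-order coefficients depend on $\eta$, and (d) comes without a rate of convergence.

### 1.4 Structure of the paper

Section 2 fixes the setting. Section 3 states the general theorems and reduces the one on slow switching to two propositions. Section 4 presents the systems in (b) and (d). Sections 5 and 6 contain the proofs, and Appendix A treats the existence of ground states.

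## 2 Mathematical framework

### 2.1 Dynamics and coupling constants

Let $\mathcal A$ be a separable unital $C^*$-algebra with a strongly continuous dynamics, whose generator $\delta$ is formally $i[H_0,\cdot\,]$. Fix self-adjoint $V_1,\dots,V_k\in\mathcal A$ and set

$$V(a)=\sum_i a_iV_i,\qquad \mathcal V=\Big\{V(a):\sum_i|a_i|\le1\Big\}.$$

For $\lambda\in\mathbb R^k$, let $\tau^\lambda$ be the dynamics generated by $\delta_\lambda=\delta+i[V(\lambda),\cdot\,]$. The perturbation $V$ and the observable $B$ are taken from $\mathcal V$. Any given pair is covered by the choice $V_1=V$, $V_2=B$.

The examples we have in mind are finite systems, lattice fermions, and spin systems on subsets of $\mathbb Z^d$ whose interaction satisfies

$$\sup_z\sum_{Z\ni z}\|\Phi(Z)\|\,e^{\mu\operatorname{diam}(Z)^p}<\infty\tag{2.1}$$

for some $\mu>0$ and $p\in(0,1]$. In the last case, let $\mathcal A_L$ be the algebra of the ball of radius $L$ around the origin. If the $V_i$ have finite support, the Lieb–Robinson bound (see [HW, Appendix A] and [NSY]) gives

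$$\operatorname{dist}\big(\tau_t^\lambda(V_i),\mathcal A_L\big)\le Ce^{C|t|-cL^p},\tag{2.2}$$

locally uniformly in $\lambda$. For a subalgebra $\mathcal B$, we write $\|\omega-\omega'\|_{\mathcal B}$ for the norm of the restriction of $\omega-\omega'$ to $\mathcal B$.

### 2.2 Ground states and their energy

A state $\omega$ is a ground state at $\lambda$ if $-i\omega(A^*\delta_\lambda(A))\ge0$ for all $A\in D(\delta)$. In its GNS representation, whose symbol we suppress, $\tau^\lambda$ is then implemented by an operator $K\ge0$ that annihilates the cyclic vector $\Omega$. We put $\tilde X=X-\omega(X)$, $v=\tilde V\Omega$ and $b=\tilde B\Omega$.

To speak of almost every $\lambda$ in infinite volume, we need ground states at different couplings to belong to the same thermodynamic limit. Given $E:\mathbb R^k\to\mathbb R$, let $\mathcal G_\lambda$ be the set of states satisfying

$$-i\omega(A^*\delta_\lambda(A))+\omega(A^*V(u)A)\ge\big(E(\lambda+u)-E(\lambda)\big)\,\omega(A^*A)\tag{2.3}$$

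for all $u\in\mathbb R^k$ and $A\in D(\delta)$. Since $D(\delta)\Omega$ is a core for $K$, this says that $\omega$ is a ground state and that

$$K+V(u)\ge E(\lambda+u)-E(\lambda)\qquad\text{for all }u .\tag{2.4}$$

We call $E$ a *ground state energy* if every $\mathcal G_\lambda$ is nonempty. The next lemma, proved in Appendix A, shows that this is no restriction on the system.

**Lemma 2.1.**

*(i) In a finite system, the lowest eigenvalue is a ground state energy, and $\mathcal G_\lambda$ consists of all ground states. For a spin system, pass to a subsequence of volumes along which the lowest eigenvalues satisfy $E_n(\lambda)-E_n(0)\to E(\lambda)$. Then all weak$^*$ limit points of finite-volume ground states at $\lambda$ lie in $\mathcal G_\lambda$.*

*(ii) Let $\omega$ be any ground state at some $\lambda_0$. Then $E(\lambda)=\inf\operatorname{spec}(K+V(\lambda-\lambda_0))$ is a ground state energy, and $\omega\in\mathcal G_{\lambda_0}$.*

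*(iii) Let $\omega\in\mathcal G_\lambda$, and let $\psi_n$ be unit vectors with $\|K^{1/2}\psi_n\|\to0$. Then all weak$^*$ limit points of their vector states lie in $\mathcal G_\lambda$.*

From now on we fix a ground state energy $E$. Taking $A=1$ in (2.3) gives

$$E(\lambda+u)\le E(\lambda)+\omega(V(u))\qquad\text{for }\omega\in\mathcal G_\lambda .\tag{2.5}$$

Hence $E$ is concave and $|E(\lambda+u)-E(\lambda)|\le\|V(u)\|$. By (2.3), the set $\{(\lambda,\omega):\omega\in\mathcal G_\lambda\}$ is closed, and each $\mathcal G_\lambda$ is weak$^*$ compact.

### 2.3 Adiabatic switching

A *switching function* is a smooth $f:\mathbb R\to[0,1]$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. For $\omega\in\mathcal G_\lambda$ and $\varepsilon,\eta>0$, let $\Psi_t$ solve

$$i\eta\,\partial_t\Psi_t=\big(K+\varepsilon f(t)\tilde V\big)\Psi_t,\qquad \Psi_t=\Omega\quad\text{for }t\le-1 .\tag{2.6}$$

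Using $\tilde V$ in place of $V$ only changes a phase. We write $\langle X\rangle_t=\langle\Psi_t,X\Psi_t\rangle$. The response is $\Sigma_B^{\varepsilon,\eta,f}(t)=\langle\tilde B\rangle_t$.

## 3 Main results: Response theory for gapless systems

### 3.1 Response theory

We begin with the formal version of (1.2).

**(LSC) Local stability condition.** A ground state is *locally stable with constant $\chi>0$* if $K+u\tilde X\ge-\chi u^2$ for all $X\in\mathcal V$ and $u\in\mathbb R$. ⋄

Optimizing in $u$, or choosing $|u|=\sqrt{\gamma/\chi}$ with $\gamma>0$, we obtain

$$|\langle\psi,\tilde X\psi\rangle|\le2\sqrt\chi\,\|\psi\|\,\|K^{1/2}\psi\|,\qquad \pm\tilde X\le\sqrt{\chi/\gamma}\,(K+\gamma).\tag{3.1}$$

**Proposition 3.1 (Local stability is typical).** *For every $\chi>0$ there is a closed set $G_\chi\subset\mathbb R^k$ such that every $\omega\in\mathcal G_\lambda$ with $\lambda\in G_\chi$ is locally stable with constant $\chi$. The complement of $G_\chi$ meets each translate of $[0,1]^k$ in measure at most $6\chi^{-1}\sum_i\|V_i\|$.*

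**Theorem 3.2 (Response theory to all orders).** *Fix $n\in\mathbb N$, $T\ge0$ and a switching function $f$. There is a constant $C$, depending only on $n$, $T$ and $f$, with the following property.*

*Let $\omega$ be locally stable with constant $\chi$, and let $V,B\in\mathcal V$. Then there are coefficients $\sigma_{B,j}^{\eta,f}(t)$, independent of $\varepsilon$, such that*

$$\Big|\Sigma_B^{\varepsilon,\eta,f}(t)-\sum_{j=1}^n\varepsilon^j\sigma_{B,j}^{\eta,f}(t)\Big|\le C\chi\varepsilon\Big(\frac{\chi\varepsilon^2}{\eta}\Big)^{n/2}\tag{3.2}$$

*for all $t\le T$ and $\eta\ge4\chi\varepsilon^2$. They satisfy $|\sigma_{B,j}^{\eta,f}(t)|\le C\chi(\chi/\eta)^{(j-1)/2}$ for $j\le n$ and $t\le T$.*

*Moreover, the limit (1.1) exists, $|\sigma_{B,1}|\le2\chi$, and $\sigma_{B,1}^{\eta,f}(t)\to\sigma_{B,1}$ as $\eta\to0$, uniformly in $t\ge0$.*

The Hamiltonian enters neither $C$ nor the bound on the exceptional set. In particular, both are uniform in the volume. Letting $\chi\to\infty$ gives the following.

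**Corollary 3.3.** *For almost every $\lambda$, all $\omega\in\mathcal G_\lambda$ and all $V,B\in\mathcal V$, we have $\varepsilon^{-1}\Sigma_B^{\varepsilon,\eta,f}(t)\to\sigma_{B,1}$ as $\eta\to0$ and $\varepsilon^2/\eta\to0$, locally uniformly in $t\ge0$.*

We turn to slower switching. We say that *Kubo's formula holds without restriction at $\lambda$* if

$$\lim_{(\varepsilon,\eta)\to(0,0)}\ \sup_{t\ge0}\big|\varepsilon^{-1}\Sigma_B^{\varepsilon,\eta,f}(t)-\sigma_{B,1}\big|=0\tag{3.3}$$

for all $\omega\in\mathcal G_\lambda$, all $V,B\in\mathcal V$ and all switching functions. Each of the next two conditions limits the strength of the orthogonality catastrophe.

**(OC$_{\rm ball}$) Few ground states can be distinguished in a ball.** The system is a spin system satisfying (2.1), and the $V_i$ have finite support. There is $\theta\in(0,p/2)$ such that the following holds for every bounded $Q\subset\mathbb R^k$ and every $c>0$: the maximal number of states in $\bigcup_{\lambda\in Q}\mathcal G_\lambda$ with pairwise distances at least $c$ on $\mathcal A_L$ is $O(L^\theta)$. ⋄

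**(OC$_{\rm future}$) No catastrophe is visible in the future.** There are a unital $C^*$-subalgebra $\mathcal A_+$ and a norm-continuous family of unitaries $U_\lambda\in\mathcal A$ such that:

1. $\operatorname{dist}\big(U_\lambda\tau_t^\lambda(V_i)U_\lambda^*,\mathcal A_+\big)=o(t^{-1/2})$ as $t\to+\infty$, locally uniformly in $\lambda$;
2. the states $\omega^+=\omega(U_\lambda^*\,\cdot\,U_\lambda)$ on $\mathcal A_+$, with $\lambda\in\mathbb R^k$ and $\omega\in\mathcal G_\lambda$, form a norm-separable set. ⋄

For instance, suppose that all ground states are normal in one representation on a separable Hilbert space. Then (OC$_{\rm future}$) holds with $\mathcal A_+=\mathcal A$ and $U_\lambda=1$. No continuity of the states in $\lambda$ is required.

**Theorem 3.4 (Kubo's formula for all rates and times).** *Assume (OC$_{\rm ball}$) or (OC$_{\rm future}$). Then Kubo's formula holds without restriction at almost every $\lambda$.*

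### 3.2 Two susceptibilities and proof of Theorem 3.4

Call $\lambda$ *regular* if there are $m\in\mathbb R^k$ and a symmetric form $\chi^{\rm th}_\lambda$ with

$$E(\lambda+u)=E(\lambda)+m\cdot u-\tfrac12\chi^{\rm th}_\lambda(u,u)+o(|u|^2).\tag{3.4}$$

By Alexandrov's theorem for concave functions [EG], almost every $\lambda$ is regular. At such a point, (2.5) gives $\omega(V_i)=m_i$ for all $\omega\in\mathcal G_\lambda$, so (2.4) yields

$$K+\tilde V(u)\ge-\tfrac12\chi^{\rm th}_\lambda(u,u)-o(|u|^2).\tag{3.5}$$

As $E$ is Lipschitz, there is also a $\chi$ with

$$E(\lambda+ue_i)\ge E(\lambda)+um_i-\chi u^2\qquad\text{for all }u\in\mathbb R\text{ and all }i .\tag{3.6}$$

By (2.4) and convexity, (3.6) implies (LSC).

**Lemma 3.5.** *Suppose that $K+u\tilde V\ge-cu^2-o(u^2)$ as $u\to0$. Then $v\perp\ker K$ and $\|K^{-1/2}v\|^2\le c$. If $B$ satisfies such a bound as well, then*

$$\sigma_{B,1}=-2\operatorname{Re}\langle K^{-1/2}b,K^{-1/2}v\rangle .$$

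At a regular point we may therefore define the *isolated susceptibility*

$$\chi^{\rm iso}_\omega(a,a')=2\operatorname{Re}\big\langle K^{-1/2}\tilde V(a)\Omega,\,K^{-1/2}\tilde V(a')\Omega\big\rangle .$$

The lemma and (3.5) give $\chi^{\rm iso}_\omega\le\chi^{\rm th}_\lambda$ as forms. This is the zero-temperature version of a classical inequality [F, W], and a difference between the two susceptibilities has been read as a failure of ergodicity since [K]. The next two propositions describe what equality and strict inequality imply.

**Proposition 3.6 (Equal susceptibilities).** *Let $\lambda$ be regular, and suppose that $\chi^{\rm iso}_\omega=\chi^{\rm th}_\lambda$ for all $\omega\in\mathcal G_\lambda$. Then Kubo's formula holds without restriction at $\lambda$.*

**Proposition 3.7 (Unequal susceptibilities).** *Let $\lambda$ be regular and $\omega\in\mathcal G_\lambda$, and suppose that $\chi^{\rm iso}_\omega(e_i,e_i)<\chi^{\rm th}_\lambda(e_i,e_i)$. Then there are $c,\gamma_0>0$ with the following property.*

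*Let $0<|\varepsilon|<c$, $\lambda'=\lambda+\varepsilon e_i$ and $\gamma=\gamma_0\varepsilon^2$. Let $\mathcal B$ be a unital $C^*$-subalgebra with*

$$\gamma\int_0^\infty e^{-\gamma t}\operatorname{dist}\big(\tau_t^{\lambda'}(V_i),\mathcal B\big)\,dt\le c|\varepsilon| .\tag{3.7}$$

*Then $\|\omega-\omega'\|_{\mathcal B}\ge c$ for every $\omega'\in\mathcal G_{\lambda'}$.*

*Proof of Theorem 3.4.* Let $N_i$ be the set of regular $\lambda$ at which some $\omega\in\mathcal G_\lambda$ has $\chi^{\rm iso}_\omega(e_i,e_i)<\chi^{\rm th}_\lambda(e_i,e_i)$. A nonnegative form with zero diagonal vanishes. By Proposition 3.6, it thus suffices to show that each $N_i$ is a null set.

We first check that $N_i$ is measurable. With $V=V_i$, the function

$$q_\gamma(\lambda,\omega)=i\int_0^\infty e^{-\gamma s}\omega\big([\tau_s^\lambda(V),V]\big)\,ds=2\big\langle v,K(K^2+\gamma^2)^{-1}v\big\rangle$$

is jointly continuous. Hence its minimum over $\mathcal G_\lambda$ is lower semicontinuous in $\lambda$. At regular points, $q_\gamma$ increases to $\chi^{\rm iso}_\omega(e_i,e_i)$ as $\gamma\downarrow0$. By Dini's theorem, a regular $\lambda$ lies outside $N_i$ exactly when $\sup_\gamma\min_\omega q_\gamma=\chi^{\rm th}_\lambda(e_i,e_i)$. This is a measurable condition.

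Suppose that $N_i$ has positive measure. By Fubini's theorem, it meets some line parallel to $e_i$ in a set of positive length. For each $\lambda$ in this set, choose $\omega_\lambda$ with strict inequality. We apply Proposition 3.7 as follows.

- Under (OC$_{\rm ball}$), choose $\beta$ with $2/p<\beta<1/\theta$, and take $\mathcal B=\mathcal A_L$ with $L=|\varepsilon|^{-\beta}$. Split the integral in (3.7) at a small multiple of $L^p$. By (2.2), it is $o(\varepsilon)$.
- Under (OC$_{\rm future}$), take $\mathcal B=U_{\lambda'}^*\mathcal A_+U_{\lambda'}$. The left side of (3.7) is $o(\sqrt\gamma)=o(\varepsilon)$. Moreover, $\|\omega_\lambda-\omega'\|_{\mathcal B}\le\|\omega_\lambda^+-\omega'^+\|_{\mathcal A_+}+2\|U_\lambda-U_{\lambda'}\|$.

By countable subadditivity, there are $c>0$ and a subset $N$ of our set, of diameter less than $c$ and outer length $\ell>0$, such that any two distinct $\lambda,\lambda'\in N$ satisfy

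$$\|\omega_\lambda-\omega_{\lambda'}\|_{\mathcal A_L}\ge c\ \text{ for }L\ge|\lambda-\lambda'|^{-\beta},\qquad\text{respectively}\qquad\|\omega^+_\lambda-\omega^+_{\lambda'}\|_{\mathcal A_+}\ge c .$$

In the first case, a maximal $r$-separated subset of $N$ has at least $\ell/(2r)$ points. With $r=L^{-1/\beta}$, this gives at least $\ell L^{1/\beta}/2$ states that are $c$-separated on $\mathcal A_L$, contradicting $\theta<1/\beta$. In the second case, the uncountability of $N$ contradicts separability. ∎

## 4 Two exemplary systems

### 4.1 Fermi gases with an interacting defect

Let $h$ be a self-adjoint operator on a separable one-particle space $\mathfrak h$, with the Fermi energy at $0$. Let $\mathcal A=\mathrm{CAR}(\mathfrak h)$. The defect is a finite-dimensional subspace $\mathfrak s\subset\mathfrak h$. Let $W_0,V_1,\dots,V_k$ be *arbitrary* even self-adjoint elements of $\mathrm{CAR}(\mathfrak s)$, and consider

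$$H_0+V(\lambda)=d\Gamma(h)+W_0+V(\lambda).\tag{4.1}$$

Our only assumption concerns the free gas at the Fermi level.

**(FL) Regularity at the Fermi level.** There are separable Hilbert spaces $\mathfrak k$ and $\mathfrak h_2$, an injective self-adjoint operator $h_2$ on $\mathfrak h_2$, and an isometry

$$\iota:\mathfrak h\to L^2(\mathbb R,de;\mathfrak k)\oplus\mathfrak h_2$$

that intertwines $e^{ith}$ with $e^{ite}\oplus e^{ith_2}$. For $w\in\mathfrak s$, the components of $\iota w$ lie in the Sobolev space $H^2(\mathbb R;\mathfrak k)$ and in $D(|h_2|^{-1})$, respectively. ⋄

**Theorem 4.1.** *Assume (FL), and fix any ground state energy for (4.1). Then Kubo's formula holds without restriction at almost every $\lambda$.*

Assumption (FL) holds in the following cases, where $\mathfrak s$ consists of finitely supported vectors.

*Metals.* Let $h$ be periodic and of finite range on $\mathbb Z^d$. Suppose that near the Fermi surface $S$, the Bloch Hamiltonian has a single eigenvalue $e(k)$ close to $0$, of locally constant multiplicity and with $\nabla e\ne0$. Its eigenprojection $P(k)$ is then smooth. The flow of $\nabla e/|\nabla e|^2$ provides smooth coordinates $(e,s)\in I\times S$, with Jacobian $j$, for a small interval $I\ni0$.

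Choose $\phi_1\in C_c^\infty(I;[0,1])$ equal to $1$ near $0$, and put $\phi_2=(1-\phi_1^2)^{1/2}$. Then

$$\iota g=\big(\phi_1\,j^{1/2}P\hat g,\ \phi_2(h)g\big)$$

has the required properties. Here $\mathfrak k$ is a vector-valued $L^2(S)$, and $\mathfrak h_2$ is the spectral subspace of $h$ for $\operatorname{supp}\phi_2$.

*Gapless edges.* The same construction applies to a half-plane system that is periodic along its edge, if $0$ lies in a bulk gap and is crossed by simple edge bands with nonzero velocity. The defect may sit on the edge, a situation excluded in [HW].

*Quantum dots.* Assumption (FL) is stable under direct sums. One may thus add finitely many orbitals of nonzero energy to several metallic leads, and put all remaining terms into $W_0$. This covers the Anderson impurity model. With $k=1$ and $V_1$ the charge on the dot, Theorem 4.1 applies to every repulsion, every hybridization and almost every gate voltage.

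*Anderson insulators and Weyl semimetals.* If $h$ is injective and $\mathfrak s\subset D(|h|^{-1})$, one can take $\mathfrak k=0$. This holds almost surely in the regime of fractional moment localization [AM]. It also holds for conical band crossings in three dimensions.

### 4.2 A spin chain in which Kubo's formula fails

Put two spins at each site $j\in\mathbb N$. Let $Z_j$ be the third Pauli matrix of the first spin, and let $\sigma_j^1,\sigma_j^3$ be Pauli matrices of the second. Set

$$J_j=2^{-j},\qquad \Delta_j=J_j^2/j,\qquad h_j(\rho)=J_j(J_j-\rho)\sigma_j^3+\Delta_j\sigma_j^1 .$$

In the ground state of $h_j(0)$, the expectation of $\sigma_j^3$ is $s_j=-(1+j^{-2})^{-1/2}$. Define

$$\Theta=\sum_jJ_jZ_j,\qquad X=-\sum_jJ_j(\sigma_j^3-s_j),$$

$$H_0=\sum_jh_j(0)+\Theta X+20\,\Theta^2,\qquad V=X+40\,\Theta .$$

All sums converge in norm. The interaction satisfies (2.1) with $p=1$, and $V$ is exponentially localized. We take $k=1$, $V_1=V$ and $E(\lambda)=\min\operatorname{spec}(H_0+\lambda V)$.

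**Theorem 4.2 (The threshold is sharp).** *Every $\lambda\in(-1,1)$ is regular, and there is $\omega\in\mathcal G_\lambda$ such that, for every switching function,*

$$\limsup_{\varepsilon\to0}\ \sup_{\eta\le\varepsilon^2|\log\varepsilon|^{-4}}\ \sup_{t\ge0}\ \varepsilon^{-1}\Sigma_V^{\varepsilon,\eta,f}(t)\le\sigma_{V,1}-\tfrac12 .$$

Thus the exponent $2$ in Corollary 3.3 cannot be improved, and Theorem 3.4 needs some hypothesis. In this chain, the ground state stores the binary digits of $\lambda$ in the spins $Z_j$.

## 5 Energy estimates: Proofs for Section 3

### 5.1 Local stability: Proofs of Proposition 3.1 and Lemma 3.5

*Proof of Proposition 3.1.* Let $G_\chi$ be the set of $\lambda$ for which (3.6) holds with some $m$. By (2.5), necessarily $m_i=\omega(V_i)$ for all $\omega\in\mathcal G_\lambda$. In particular $m$ is bounded, so $G_\chi$ is closed. By (2.4), the inequality in (LSC) holds for $X=\pm V_i$, and hence for their convex combinations.

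Let $g$ be the restriction of $E$ to a line parallel to $e_i$. Then $\nu=-g''$ is a positive measure of mass at most $2\|V_i\|$. By the Hardy–Littlewood maximal inequality, all $s$ outside a set of length $6\|V_i\|/\chi$ satisfy

$$\nu([s-r,s+r])\le2\chi r\qquad\text{for all }r>0 .$$

At such a point $g$ is differentiable, and

$$g(s+u)-g(s)-ug'(s)\ge-\int_0^{|u|}2\chi r\,dr=-\chi u^2 .$$

Fubini's theorem and a sum over $i$ finish the proof. ∎

*Proof of Lemma 3.5.* Test the hypothesis with $\psi=\Omega-u(K+\gamma)^{-1}v$. Since $K(K+\gamma)^{-2}\le(K+\gamma)^{-1}$,

$$\langle\psi,(K+u\tilde V)\psi\rangle\le-u^2\langle v,(K+\gamma)^{-1}v\rangle+O(u^3).$$

Letting $u\to0$ gives $\langle v,(K+\gamma)^{-1}v\rangle\le c$ for every $\gamma>0$, which is the first claim. The expression under the limit in (1.1) equals $-2\operatorname{Re}\langle b,(K-i\gamma)^{-1}v\rangle$. The second claim follows by dominated convergence. ∎

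### 5.2 The expansion: Proof of Theorem 3.2

Put

$$\hat K=K/\eta,\qquad W=\tilde V/\sqrt{\chi\eta},\qquad\alpha=\varepsilon\sqrt{\chi/\eta}\le\tfrac12,\qquad\|\psi\|_\pm=\|(1+\hat K)^{\pm1/2}\psi\| .$$

Equation (2.6) becomes $i\dot\Psi=(\hat K+\alpha fW)\Psi$. By (3.1) with $\gamma=\eta$,

$$\|W\psi\|_-\le\|\psi\|_+,\qquad|\langle\varphi,\tilde B\psi\rangle|\le\sqrt{\chi\eta}\,\|\varphi\|_+\|\psi\|_+ .\tag{5.1}$$

**Lemma 5.1.** *Let $0\le\alpha\le1/2$. Let $F$ be smooth and vanish for $t\le-1$, and let $\varphi$ solve $i\dot\varphi=(\hat K+\alpha fW)\varphi+F$ with $\varphi(-1)=0$. Then*

$$\sup_{t\le T}\|\varphi\|_+\le C_{T,f}\,\sup_{t\le T}\big(\|F\|_-+\|\dot F\|_-\big).$$

*Proof.* Let $M=1+\hat K+\alpha fW$. Then $\frac12(1+\hat K)\le M\le\frac32(1+\hat K)$. Solutions of the homogeneous equation satisfy

$$\big|\partial_t\langle\psi,M\psi\rangle\big|=\alpha|\dot f|\,|\langle\psi,W\psi\rangle|\le|\dot f|\,\langle\psi,M\psi\rangle .$$

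So the propagator is bounded in $\|\cdot\|_+$ by a constant depending only on $f$.

The vector $z=\varphi+M^{-1}F$ vanishes at $t=-1$ and solves

$$i\dot z=(M-1)z+G,\qquad G=M^{-1}F+iM^{-1}\dot F-i\alpha\dot fM^{-1}WM^{-1}F .$$

Since $\|M^{-1}\psi\|_+\le2\|\psi\|_-$, we have $\|G\|_+\le C(\|F\|_-+\|\dot F\|_-)$. Duhamel's formula now bounds $z$, and hence $\varphi$. ∎

Define $\psi_0=\Omega$ and

$$\psi_j(t)=-i\int_0^\infty e^{-is\hat K}\,(fW\psi_{j-1})(t-s)\,ds .$$

These vectors are smooth in $t$. The derivative $\partial_t^r\psi_j$ solves the equation of Lemma 5.1 with $\alpha=0$ and source $\partial_t^r(fW\psi_{j-1})$. Induction on $j$, using (5.1), gives

$$\sup_{t\le T}\|\partial_t^r\psi_j\|_+\le C_{j,r,T,f}\qquad\text{for all }j,r .$$

The remainder $\Psi-\sum_{j\le n}\alpha^j\psi_j$ solves the equation of Lemma 5.1 with source $\alpha^{n+1}fW\psi_n$. Its norm $\|\cdot\|_+$ is therefore at most $C\alpha^{n+1}$. Set

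$$\sigma_{B,j}^{\eta,f}=(\chi/\eta)^{j/2}\sum_{l=0}^j\langle\psi_l,\tilde B\psi_{j-l}\rangle .$$

Since $\sqrt{\chi\eta}\,\alpha=\chi\varepsilon$, both (3.2) and the bound on the coefficients follow from (5.1).

Lemma 3.5 shows that $\sigma_{B,1}$ exists and that $|\sigma_{B,1}|\le2\chi$. Let $g(x)=\int\dot f(s)e^{isx}\,ds$. For $t\ge0$, an integration by parts in $\psi_1$ gives

$$\sigma_{B,1}^{\eta,f}(t)-\sigma_{B,1}=2\operatorname{Re}\big\langle K^{-1/2}b,\ e^{-itK/\eta}g(K/\eta)K^{-1/2}v\big\rangle .$$

The function $g$ is bounded and vanishes at infinity. Hence $g(K/\eta)\to0$ strongly on $(\ker K)^\perp$, which completes the proof. ∎

### 5.3 Equal susceptibilities: Proof of Proposition 3.6

We show that the driven state has minimal energy up to $o(\varepsilon^2)$. This determines the response, even if the state has become orthogonal to $\Omega$.

Write $V=V(a)$, $B=V(a')$ and $\chi_0=\chi^{\rm th}_\lambda(a,a)$. Constants $C$ depend only on $\chi$ and $f$.

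*Step 1: The energy stays of order $\varepsilon^2$.* The energy satisfies

$$\mathcal E(t):=\langle K+\varepsilon f\tilde V\rangle_t=\varepsilon\int_{-1}^t\dot f(s)\,\langle\tilde V\rangle_s\,ds .\tag{5.2}$$

Thus $y=\sup_t\|K^{1/2}\Psi_t\|$ is finite, and (3.1) gives $y^2\le C\varepsilon y$. Applying (3.1) again, now to $e^{-isK}\Psi_t$, we obtain

$$\langle K\rangle_t\le C\varepsilon^2,\qquad|\langle\tau^\lambda_s(\tilde V)\rangle_t|\le C\varepsilon\qquad\text{for all }s,t,\eta .\tag{5.3}$$

*Step 2: A partial inverse of the Liouvillian.* For $\gamma>0$, put

$$A=-\frac12\int_{\mathbb R}\operatorname{sgn}(s)\,e^{-\gamma|s|}\,\tau_s^\lambda(\tilde V)\,ds,\qquad R=\frac\gamma2\int_{\mathbb R}e^{-\gamma|s|}\,\tau_s^\lambda(\tilde V)\,ds .$$

Then $\delta_\lambda(A)=\tilde V-R$. This is the decomposition used in [T, HW], with $\gamma$ in the role of the gap. Here the low-frequency part $R$ has to be controlled by other means.

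Let $D_1=i[A,\tilde V]$ and $D_2=i[A,\delta_\lambda(A)]$. In the GNS representation of any $\omega'\in\mathcal G_\lambda$ we have $A\Omega=-iK(K^2+\gamma^2)^{-1}v$. Therefore

$$\omega'(D_1)=-2\Big\langle v,\frac K{K^2+\gamma^2}\,v\Big\rangle,\qquad\omega'(D_2)=-2\Big\langle v,\frac{K^3}{(K^2+\gamma^2)^2}\,v\Big\rangle .$$

By hypothesis, both expressions decrease to $-\chi_0$ as $\gamma\downarrow0$. By Dini's theorem, the convergence is uniform on $\mathcal G_\lambda$.

Fix $\kappa\in(0,1)$, and choose $\gamma$ so that both errors are at most $\kappa$. Then (5.3) and Lemma 2.1(iii) show that, for all sufficiently small $\varepsilon$,

$$|\langle D_l\rangle_t+\chi_0|\le2\kappa\qquad\text{for }l=1,2\text{ and all }t,\eta .\tag{5.4}$$

*Step 3: The low-frequency part does not respond.* Since $\delta_\lambda(A)$ is bounded,

$$e^{iuA}(K+u\tilde V)e^{-iuA}=K+uR+u^2\big(D_1-\tfrac12D_2\big)+O(u^3),$$

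with the remainder measured in norm. By (3.5), the left side is at least $-\frac12\chi_0u^2-o(u^2)$. Take the expectation in $\Psi_t$ and use (5.3) and (5.4). The terms containing $\chi_0$ cancel, and we are left with

$$-u\langle R\rangle_t\le C\varepsilon^2+3\kappa u^2+o(u^2).$$

The choice $u=\pm\varepsilon/\sqrt\kappa$ gives, for small $\varepsilon$,

$$|\langle R\rangle_t|\le C\sqrt\kappa\,\varepsilon\qquad\text{for all }t,\eta .\tag{5.5}$$

*Step 4: The work done.* The Heisenberg equation for $A$ reads

$$\langle\tilde V\rangle_t=\langle R\rangle_t+\varepsilon f\langle D_1\rangle_t+\eta\,\partial_t\langle A\rangle_t .$$

Insert this into (5.2) and integrate the last term by parts. By (5.3), $|\langle A\rangle_t|\le C\varepsilon/\gamma$. Together with (5.4) and (5.5), this gives

$$\sup_{t\ge0}\big|\mathcal E(t)+\tfrac12\chi_0\varepsilon^2\big|\le C\varepsilon^2\big(\sqrt\kappa+\eta/\gamma\big).$$

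As $\kappa$ was arbitrary, $\mathcal E(t)=-\frac12\chi_0\varepsilon^2+o(\varepsilon^2)$ as $(\varepsilon,\eta)\to(0,0)$, uniformly in $t\ge0$.

*Step 5: Conclusion.* Fix $r\in\mathbb R$, and apply (3.5) with $u=\varepsilon(a+ra')$. For $t\ge0$,

$$\mathcal E(t)+r\varepsilon\langle\tilde B\rangle_t\ge-\tfrac12\varepsilon^2\chi^{\rm th}_\lambda(a+ra',a+ra')-o(\varepsilon^2).$$

By Step 4, this means

$$r\big(\varepsilon^{-1}\langle\tilde B\rangle_t+\chi^{\rm th}_\lambda(a,a')\big)\ge-\tfrac12r^2\chi^{\rm th}_\lambda(a',a')-o(1).$$

Using both signs of $r$ and then letting $r\to0$, we find $\varepsilon^{-1}\langle\tilde B\rangle_t\to-\chi^{\rm th}_\lambda(a,a')$, uniformly in $t\ge0$. By hypothesis and Lemma 3.5, this limit is $\sigma_{B,1}$. ∎

### 5.4 Unequal susceptibilities: Proof of Proposition 3.7

Let $V=V_i$ and $\tilde V=V-m_i$, and let $\chi$ be as in (3.6). Abbreviate the two diagonal entries by $\chi^{\rm iso}<\chi^{\rm th}$. For a number $\alpha\in(0,\frac12]$ to be chosen below, put

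$$\gamma=\frac{\chi\varepsilon^2}{\alpha^2},\qquad Y=\gamma\int_0^\infty e^{-\gamma t}\,\tau_t^{\lambda'}(\tilde V)\,dt .$$

We show that $Y$ distinguishes $\omega$ from $\omega'$. Constants $C$ are numerical.

*Step 1: The mean in $\omega'$.* By invariance, $\omega'(Y)=\omega'(\tilde V)$. By (2.5), $\omega'(V)$ is a supergradient of $s\mapsto E(\lambda+se_i)$ at $s=\varepsilon$. It therefore lies between the two difference quotients formed with $\varepsilon$ and $(1\pm r)\varepsilon$. Using (3.4) and letting $r\to0$, we obtain

$$\omega'(Y)=-\varepsilon\chi^{\rm th}+o(\varepsilon),\tag{5.6}$$

uniformly in $\omega'\in\mathcal G_{\lambda'}$.

*Step 2: The mean in $\omega$.* Let $K'=K+\varepsilon\tilde V$, and write $e^{-itK'}\Omega=\Omega+\varphi_t$. The expectation of $K'$ in this vector is zero, so (3.1) gives

$$\|K^{1/2}\varphi_t\|\le2\sqrt\chi\,|\varepsilon| .$$

By Lemma 3.5, $|\partial_t\langle\Omega,\varphi_t\rangle|=|\varepsilon\langle v,\varphi_t\rangle|\le2\chi\varepsilon^2$. Hence

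$$\|\varphi_t\|^2=-2\operatorname{Re}\langle\Omega,\varphi_t\rangle\le4\chi\varepsilon^2t .$$

Another application of (3.1) yields $|\langle\varphi_t,\tilde V\varphi_t\rangle|\le8\chi^{3/2}\varepsilon^2\sqrt t$. This term contributes at most $8\chi\alpha|\varepsilon|$ to $\omega(Y)$.

For the term linear in $\varphi_t$, we use

$$\gamma\int_0^\infty e^{-\gamma t}\varphi_t\,dt=-\varepsilon(K'-i\gamma)^{-1}v .$$

With $S=(K+\gamma)^{1/2}$, we have

$$\|S^{-1}\varepsilon\tilde VS^{-1}\|\le\alpha,\qquad\|S(K-i\gamma)^{-1}S\|\le\sqrt2,\qquad\|S^{-1}v\|^2\le\chi .$$

By the Neumann series, replacing $K'$ with $K$ changes $\langle v,(K'-i\gamma)^{-1}v\rangle$ by at most $C\chi\alpha$. Finally, $2\operatorname{Re}\langle v,(K-i\gamma)^{-1}v\rangle\to\chi^{\rm iso}$ as $\gamma\to0$. Altogether,

$$|\omega(Y)+\varepsilon\chi^{\rm iso}|\le C\chi\alpha|\varepsilon|+o(\varepsilon).\tag{5.7}$$

*Step 3: Second moments.* In the representation of $\omega$, let $K'$ be as above. In that of $\omega'$, let $K'$ be the GNS Hamiltonian plus the constant $E(\lambda')-E(\lambda)-\varepsilon m_i\le0$. In both cases $K'$ implements $\tau^{\lambda'}$ and has nonpositive expectation in the cyclic vector. By (2.4) and (3.6),

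$$K'+u\tilde V\ge-\chi(\varepsilon+u)^2\qquad\text{for all }u\in\mathbb R .$$

Hence $M=K'+2\gamma$ satisfies $M\ge\gamma$ and $M+u\tilde V\ge-2\chi u^2$.

For $j\ge0$, let $P_j$ be the spectral projection of $M$ for $[2^j\gamma,2^{j+1}\gamma)$. Optimizing in $u$ on the range of $P_0+\dots+P_j$ gives

$$\|P_j\tilde VP_l\|\le4\sqrt{\chi\gamma}\,2^{j/2}\qquad\text{for }l\le j .$$

The same bound holds for $Y$, since the $P_j$ commute with the dynamics. Moreover, $i[M,Y]=\gamma(Y-\tilde V)$. For $j\ge l+2$, this implies

$$\|P_jYP_l\|\le\frac{\|P_j[M,Y]P_l\|}{(2^j-2^{l+1})\gamma}\le16\sqrt{\chi\gamma}\,2^{-j/2}.$$

These bounds and their adjoints give

$$\|P_jYP_l\|\le16\sqrt{\chi\gamma}\;2^{l/2}\,2^{-|j-l|/2}\qquad\text{for all }j,l .$$

By Young's convolution inequality, $\|Y\psi\|^2\le C\chi\langle\psi,M\psi\rangle$. Therefore

$$\omega(Y^2)+\omega'(Y^2)\le C\chi\gamma=C\chi^2\varepsilon^2/\alpha^2 .\tag{5.8}$$

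*Step 4: Conclusion.* Let $d=\chi^{\rm th}-\chi^{\rm iso}>0$. Fix $\alpha$ so small that (5.6) and (5.7) give $|\omega(Y)-\omega'(Y)|\ge d|\varepsilon|/2$ for all small $\varepsilon$. This fixes $\gamma_0=\chi/\alpha^2$.

If (3.7) holds with $c\le d/16$, there is a self-adjoint $Y'\in\mathcal B$ with $\|Y-Y'\|\le d|\varepsilon|/8$. Let $\nu$ and $\nu'$ be its spectral distributions in $\omega$ and $\omega'$. The total mass of $|\nu-\nu'|$ is at most $\|\omega-\omega'\|_{\mathcal B}$. By the Cauchy–Schwarz inequality,

$$\frac{d^2\varepsilon^2}{16}\le\Big|\int y\,d(\nu-\nu')\Big|^2\le\|\omega-\omega'\|_{\mathcal B}\,\big(\omega(Y'^2)+\omega'(Y'^2)\big).$$

By (5.8), the last factor is $O(\varepsilon^2)$. The claim follows after decreasing $c$. ∎

## 6 The examples: Proofs for Section 4

### 6.1 Fermi gases: Proof of Theorem 4.1

By Theorem 3.4, it suffices to verify (OC$_{\rm future}$).

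*Step 1: Reduction.* We may assume that $\iota$ is onto. Indeed, its range reduces the one-particle dynamics, whose generator has no kernel. Add the modes in the orthogonal complement as a decoupled free gas in its Fermi sea. The Fermi sea is even, so every $\omega\in\mathcal G_\lambda$ has a product extension. This extension satisfies (2.4) with the same $E$ and has the same response.

After a Fourier transform, $e^{ith}$ acts on the first summand by $g(x)\mapsto g(x+t)$. Define the space of incoming modes and the future algebra by

$$\mathfrak f=L^2\big((-\infty,0);\mathfrak k\big),\qquad\mathcal A_+=\mathrm{CAR}(\mathfrak f\oplus\mathfrak h_2).$$

The Sobolev condition in (FL) says that the first component of $w\in\mathfrak s$ is square integrable with weight $(1+x^2)^2$. Hence

$$\begin{aligned}\operatorname{dist}(e^{ith}w,\mathfrak f\oplus\mathfrak h_2)&\le C(1+t)^{-2}&&\text{for }t\ge0,\\ \operatorname{dist}(e^{ith}w,\mathfrak f^\perp)&\le C(1+|t|)^{-2}&&\text{for }t<0 .\end{aligned}\tag{6.1}$$

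*Step 2: Comparison dynamics.* Let $W=W_0+V(\lambda)$, and let $\tau^{\rm free}$ be the free dynamics. Then

$$\tau_t^\lambda(A)=\Gamma_t\,\tau_t^{\rm free}(A)\,\Gamma_t^*,\qquad\dot\Gamma_t=i\Gamma_t\,\tau_t^{\rm free}(W),\qquad\Gamma_0=1 .$$

Write $W$ as an even polynomial in field operators from $\mathfrak s$, with coefficients affine in $\lambda$. In $\tau^{\rm free}_t(W)$, replace each vector $e^{ith}w$ by its projection onto the subspace in (6.1), and take the self-adjoint part. Call the result $W'(t)$.

The operator $W'(t)$ is even. It lies in $\mathcal A_+$ for $t\ge0$ and in $\mathrm{CAR}(\mathfrak f^\perp)$ for $t<0$, and

$$\|\tau_t^{\rm free}(W)-W'(t)\|\le C(1+|t|)^{-2}.$$

Let $\dot\Gamma'_t=i\Gamma'_tW'(t)$ with $\Gamma'_0=1$. The derivative of $\Gamma_t'\Gamma_t^*$ has norm $O(t^{-2})$. So the unitaries

$$U_\lambda=\lim_{t\to+\infty}\Gamma_t'\Gamma_t^*,\qquad U_\lambda^-=\lim_{t\to-\infty}\Gamma_t'\Gamma_t^*$$

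exist, with errors $O(1/|t|)$ locally uniformly in $\lambda$. In particular, $U_\lambda$ is norm continuous in $\lambda$. As $t\to+\infty$,

$$U_\lambda\tau_t^\lambda(V_i)U_\lambda^*=\Gamma_t'\,\tau_t^{\rm free}(V_i)\,\Gamma_t'^*+O(1/t).$$

Here $\Gamma'_t\in\mathcal A_+$, and $\tau_t^{\rm free}(V_i)$ is within $O(t^{-2})$ of $\mathcal A_+$. This proves the first part of (OC$_{\rm future}$).

*Step 3: The incoming modes are in the Fermi sea.* Fix $\omega\in\mathcal G_\lambda$, with GNS space $\mathcal H$. For $t>0$, the unitary $\Gamma'_{-t}$ commutes with $\mathrm{CAR}(\mathfrak f)$. So for $A\in\mathrm{CAR}(\mathfrak f)$,

$$\mathcal M(A):=\lim_{t\to\infty}\tau^\lambda_{-t}\tau_t^{\rm free}(A)=\lim_{t\to\infty}\Gamma_{-t}A\Gamma_{-t}^*=(U_\lambda^-)^*AU_\lambda^- .$$

The union of the translates of $\mathfrak f$ is dense in $L^2(\mathbb R;\mathfrak k)$. Hence the Møller morphism $\mathcal M$ exists on all of $\mathrm{CAR}(L^2(\mathbb R;\mathfrak k))$, and it intertwines $\tau^{\rm free}$ with $\tau^\lambda$.

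It follows that $\omega\circ\mathcal M$ is a ground state of the free dynamics. A free Fermi gas without zero modes has only one ground state, the Fermi sea $\omega_F$ [BR, Example 5.3.20]. Thus the cyclic vector $\xi=U_\lambda^-\Omega$ induces $\omega_F$ on $\mathrm{CAR}(\mathfrak f)$.

Let $X$ be a product of unitary Majorana operators from $\mathfrak f^\perp$. Conjugation by $X$ acts on $\mathrm{CAR}(\mathfrak f)$ as the identity or as the parity. Since $\omega_F$ is even, $X\xi$ also induces $\omega_F$ on $\mathrm{CAR}(\mathfrak f)$.

The subspaces $\mathrm{CAR}(\mathfrak f)X\xi$ span a dense subspace of $\mathcal H$. Therefore the representation of $\mathrm{CAR}(\mathfrak f)$ on $\mathcal H$ is contained in a multiple of $(\pi_F,\mathcal H_F)$, the GNS representation of $\omega_F|_{\mathrm{CAR}(\mathfrak f)}$.

*Step 4: There are finitely many excitations in $\mathfrak h_2$.* After a particle–hole transformation on the negative spectral subspace of $h_2$, the modes in $\mathfrak h_2$ have annihilation operators $a(g)$ and one-particle energy $|h_2|$. For $g\in D(h_2)$,

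$$Ka(g)\Omega+a(|h_2|g)\Omega=[W,a(g)]\Omega=\sum_l\langle g,w_l\rangle X_l\Omega .$$

The sum is finite, $X_l\in\mathcal A$, and $w_l\in D(|h_2|^{-1})$ by (FL). Integrating the derivative of $e^{-sK}a(e^{-s|h_2|}g)\Omega$ over $s\ge0$ gives the pull-through formula

$$a(g)\Omega=(\langle g|\otimes1)\,\Xi,\qquad\Xi=\sum_l\big(|h_2|\otimes1+1\otimes K\big)^{-1}(w_l\otimes X_l\Omega).$$

Since $K\ge0$, we have $\|\Xi\|\le\sum_l\||h_2|^{-1}w_l\|\,\|X_l\|<\infty$. Thus $\sum_n\|a(g_n)\Omega\|^2<\infty$ for any orthonormal basis $(g_n)$ of $\mathfrak h_2$.

By the anticommutation relations, this property persists when field operators are applied to $\Omega$. The number operator $N$ of $\mathfrak h_2$ is therefore densely defined on $\mathcal H$. A representation with this property is a multiple of the Fock representation [BR, Theorem 5.2.14].

*Step 5: Separability.* By Step 4, $\mathcal H=\mathcal F\otimes\mathcal K$, where $\mathrm{CAR}(\mathfrak h_2)$ acts on its Fock space $\mathcal F$. By irreducibility, the fields from $\mathfrak f$ take the form $(-1)^N\otimes\hat c(g)$.

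The representation $\hat c$ is the subrepresentation of $\mathrm{CAR}(\mathfrak f)$ on $\ker N$. By Step 3, it is contained in a multiple of $\pi_F$. Hence the representation of $\mathcal A_+$ on $\mathcal H$ is contained in a multiple of one fixed representation on $\mathcal F\otimes\mathcal H_F$, which depends on neither $\lambda$ nor $\omega$.

Each $\omega^+$ is the vector state of $U_\lambda\Omega$. It is thus given by a density matrix on this fixed separable space. The trace class over a separable space is separable, which proves the second part of (OC$_{\rm future}$). ∎

### 6.2 The spin chain: Proof of Theorem 4.2

*The ground state.* The $Z_j$ are conserved. With $\rho=\Theta+\lambda$,

$$H_0+\lambda V=\sum_j\big(h_j(\rho)+\rho J_js_j\big)+20\rho^2-20\lambda^2 .$$

For real $\rho$, let $e_j(\rho)$ be the lowest eigenvalue of $h_j(\rho)+\rho J_js_j$. Then $e_j'(0)=0$ and $|e_j'|\le2J_j$. For $|\rho|\le J_j/2$,

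$$|e_j''(\rho)|=\frac{J_j^2\Delta_j^2}{\big(J_j^2(J_j-\rho)^2+\Delta_j^2\big)^{3/2}}\le\frac8{j^2}.$$

Use the bound on $e_j'$ if $J_j<2|\rho|$, and the bound on $e_j''$ otherwise. This gives

$$\sum_j\big(e_j(\rho)-e_j(0)\big)\ge-8\rho^2-4\rho^2\sum_jj^{-2}\ge-15\rho^2 .$$

So for $|\lambda|<1$ the energy is minimal at $\rho=0$. Choose eigenvalues of the $Z_j$ with $\Theta=-\lambda$, and put each second spin into the ground state of $h_j(0)$. This product state $\omega$ minimizes the energy. Hence $K=H_0+\lambda V-E(\lambda)$, and $\omega\in\mathcal G_\lambda$.

Moreover, $E(\lambda)=E(0)-20\lambda^2$ on $(-1,1)$, so each such $\lambda$ is regular. Lemma 3.5 and second-order perturbation theory give $\sigma_{V,1}=\sum_je_j''(0)$.

*The dynamics.* During the switching, the second spins evolve independently under $h_j(\varepsilon f(t))$. The response is

$$\Sigma_V^{\varepsilon,\eta,f}(t)=\sum_jr_j,\qquad r_j=-J_j\big(\langle\sigma_j^3\rangle_t-s_j\big).$$

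We use three facts, each uniform in $t\ge0$.

(i) *For fixed $j$, $r_j/\varepsilon\to e_j''(0)$ as $\varepsilon,\eta\to0$.* This is Proposition 3.6 for a single gapped spin.

(ii) *For all $j$ and $\eta$, $r_j\le C\varepsilon/j^2$.* If $J_j<2\varepsilon$, then $r_j\le J_j(1+s_j)\le\varepsilon/j^2$.

If $J_j\ge2\varepsilon$, the direction of the field travels a total angle $\vartheta\le C\varepsilon/(jJ_j)\le C/j$. Precession preserves the angle between spin and field, so the Bloch vector stays within $2\vartheta$ of its initial position. That position is within $1/j$ of the south pole. Hence $|\langle\sigma_j^3\rangle_t-s_j|\le C\vartheta/j$, which gives the claim.

(iii) *Let $j$ be the index with $\varepsilon/4<J_j\le\varepsilon/2$. If $\eta\le\varepsilon^2|\log\varepsilon|^{-4}$, then $r_j\le-\varepsilon/2+o(\varepsilon)$.* The gap of this spin is always at least $2\Delta_j$, and the first two time derivatives of its Hamiltonian $h$ are $O(J_j^2)$. The adiabatic theorem [JRS, Theorem 3] bounds its distance from the instantaneous ground state by

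$$C\eta\,\sup_t\Big(\frac{\|\dot h\|+\|\ddot h\|}{\Delta_j^2}+\frac{\|\dot h\|^2}{\Delta_j^3}\Big)\le\frac{C\eta\,j^3}{J_j^2}\le\frac C{|\log\varepsilon|}.$$

Since $J_j(J_j-\varepsilon)\le-J_j^2$, the final ground state has $\langle\sigma_j^3\rangle\ge|s_j|$. So the spin flips, and $r_j=-2J_j(1+o(1))$.

Apply (i) to $j\le n$, (iii) to the one special index, and (ii) to all others. The upper limit in Theorem 4.2 is then at most $\sum_{j\le n}e_j''(0)+C/n-\frac12$. Letting $n\to\infty$ completes the proof. ∎

## A Ground states: Proof of Lemma 2.1

The statement on finite systems is immediate from (2.4). For spin systems, we replace the $V_i$ by local approximants if necessary. The subsequence then exists by the Arzelà–Ascoli theorem, since the $E_n$ are uniformly Lipschitz.

In each remaining claim we have operators $K_n\ge0$ and unit vectors $\psi_n$ with

$$K_n+V(u)\ge E(\lambda+u)-E(\lambda)-o(1),\qquad\|K_n^{1/2}\psi_n\|\to0 .$$

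In (i), these are the shifted finite-volume Hamiltonians and purifications of their ground states. In (ii), $K_n=K+V(\lambda-\lambda_0)-E(\lambda)$, and $\psi_n$ is a minimizing sequence. In (iii), $K_n=K$.

A spectral cutoff changes $\psi_n$ by $o(1)$ in norm and ensures $\|K_n\psi_n\|\to0$. Then

$$\langle A\psi_n,K_nA\psi_n\rangle=-i\langle\psi_n,A^*\delta_\lambda(A)\psi_n\rangle+o(1)$$

for $A\in D(\delta)$. In case (i) this holds for local $A$, and these form a core for $\delta$ by the Lieb–Robinson bound. Passing to a weak$^*$ limit point gives (2.3). ∎

## References

- [A] P. W. Anderson, Infrared catastrophe in Fermi gases with local scattering potentials, Phys. Rev. Lett. 18 (1967), 1049.
- [AE] J. E. Avron, A. Elgart, Adiabatic theorem without a gap condition, Commun. Math. Phys. 203 (1999), 445.
- [AM] M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies, Commun. Math. Phys. 157 (1993), 245.
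- [AW] M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Commun. Math. Phys. 130 (1990), 489.
- [BDF] S. Bachmann, W. De Roeck, M. Fraas, The adiabatic theorem and linear response theory for extended quantum systems, Commun. Math. Phys. 361 (2018), 997.
- [BP] J.-B. Bru, W. de Siqueira Pedra, *Lieb–Robinson Bounds for Multi-Commutators and Applications to Response Theory*, Springer, 2017.
- [BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.
- [BuR] D. Buchholz, J. E. Roberts, New light on infrared problems: sectors, statistics, symmetries and spectrum, arXiv:1304.2794.
- [CD] D. Cadamuro, W. Dybalski, Curing velocity superselection in non-relativistic QED by restriction to a lightcone, arXiv:1902.09478.
- [DEF] W. De Roeck, A. Elgart, M. Fraas, Derivation of Kubo's formula for disordered systems at zero temperature, Invent. Math. 235 (2024), 489.
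- [DJP] J. Dereziński, V. Jakšić, C.-A. Pillet, Miniatures on open quantum systems, arXiv:2601.20373.
- [EG] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.
- [F] H. Falk, Lower bound for the isothermal magnetic susceptibility, Phys. Rev. 165 (1968), 602.
- [GLMP] R. L. Greenblatt, M. Lange, G. Marcelli, M. Porta, Adiabatic evolution of low-temperature many-body systems, Commun. Math. Phys. 405 (2024).
- [HLW] J. Henheik, M. Lemm, T. Wessel, Response theory at low temperature for weakly interacting quantum spin systems, arXiv:2610.25249.
- [HT] J. Henheik, S. Teufel, Adiabatic theorem in the thermodynamic limit: systems with a gap in the bulk, Forum Math. Sigma 10 (2022), e4.
- [HW] J. Henheik, T. Wessel, Response theory for locally gapped systems, arXiv:2410.10809.
- [JOP] V. Jakšić, Y. Ogata, C.-A. Pillet, The Green–Kubo formula for locally interacting fermionic open systems, Ann. Henri Poincaré 8 (2007), 1013.
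- [JRS] S. Jansen, M.-B. Ruskai, R. Seiler, Bounds for the adiabatic approximation with applications to quantum computation, J. Math. Phys. 48 (2007), 102111.
- [K] R. Kubo, Statistical-mechanical theory of irreversible processes I, J. Phys. Soc. Japan 12 (1957), 570.
- [NSY] B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60 (2019), 061101.
- [PS] M. Porta, H. P. Singh, Large scale response of gapless 1d and quasi-1d systems, arXiv:2411.04023.
- [S] B. Simon, Fifteen problems in mathematical physics, in *Perspectives in Mathematics*, Birkhäuser, 1984.
- [T] S. Teufel, Non-equilibrium almost-stationary states and linear response for gapped quantum systems, Commun. Math. Phys. 373 (2020), 621.
- [vK] N. G. van Kampen, The case against linear response theory, Physica Norvegica 5 (1971), 279.
- [W] R. M. Wilcox, Bounds for the isothermal, adiabatic, and isolated static susceptibility tensors, Phys. Rev. 174 (1968), 624.
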